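\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\mathsf e}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
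\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Lyapunov exponents of mean-field particle systems\\ via McKean--Vlasov moment exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The large-$N$ behaviour of the leading Lyapunov exponents of $N$ weakly interacting diffusions on the torus $\T^d$ is determined. It is governed by the moment Lyapunov exponent of order one of the limiting McKean--Vlasov SDE, rather than by its almost sure exponent. For an explicit open and dense set of smooth interactions in dimension $d\ge2$, this quantity is strictly positive. Every such particle system is therefore chaotic for large $N$, and the number of its positive exponents tends to infinity. No small parameter and no information on the long-time behaviour of the Fokker--Planck equation are needed.

The lower bound rests on two ingredients: a comparison of pairs of particle histories, which excludes cancellations in the tangent dynamics, and a stopping argument, which handles tangent vectors concentrated on few particles.

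The results apply to mean-field Langevin dynamics. In a Kuramoto-type model, the McKean--Vlasov limit has a negative top exponent, while arbitrarily weak coupling makes the particle system chaotic.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
In this paper, we study the Lyapunov exponents $\lambda^N_1\ge\dots\ge\lambda^N_{Nd}$ of the particle system
\begin{equation}\label{particles}
\dd X^i_t=b(X^i_t,\mu^N_t)\,\dd t+\sqrt2\,\dd W^i_t\,,\qquad \mu^N_t=\frac1N\sum_{j=1}^N\delta_{X^j_t}\,,\qquad b(x,\mu)=\int K(x,y)\,\mu(\dd y)\,,
\end{equation}
on $\T^d=\R^d/(2\pi\mathbb Z)^d$. Here $K:\T^d\times\T^d\to\R^d$ is smooth and $W^1,\dots,W^N$ are independent Brownian motions. On bounded time intervals, a single particle is described as $N\to\infty$ by the coupled equations
\begin{subequations}\label{limit}
\begin{align}
\dd Y_t&=b(Y_t,\mu_t)\,\dd t+\sqrt2\,\dd W_t\,,& Y_0&=y\,,\label{SDE}\\
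\partial_t\mu_t&=\Delta\mu_t-\nabla\cdot\big(b(\cdot,\mu_t)\mu_t\big)\,,&\mu_0&=\mu\,,\label{PDE}
\end{align}
\end{subequations}
see \cite{Szn91}. Gess, Gvalani and Hu \cite{GGH25} showed that systems of the form \eqref{limit} generate a random dynamical system (RDS). Their aim was to make Lyapunov spectra, synchronisation and chaos accessible for mean-field models, and in \cite{GGH26} they obtained criteria for the synchronisation of this RDS.

The system one simulates or observes is \eqref{particles}, so one would like to know what the RDS \eqref{limit} says about its stability. Mean-field limit theorems do not answer this, since Lyapunov exponents are defined by sending $t\to\infty$ first. We show that the two limits do not commute, and we identify the correct one. The following is an informal version of Theorems \ref{thm:moment}, \ref{thm:edge} and \ref{thm:bulk}.

\begin{theorem}\label{thm:informal}
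Let $K$ belong to the open and dense set of kernels described in Assumption \ref{ass}.
\begin{enumerate}[(i)]
\item If $d\ge2$, there is $\Lambda_*>0$ such that $\liminf_{N\to\infty}\lambda^N_k\ge\Lambda_*$ for every $k\ge1$.
\item Suppose that, in the stationary state, $\mu^N$ converges to a linearly stable equilibrium $\mu_*$ of \eqref{PDE}. Let $Y$ solve \eqref{SDE} with $\mu_t\equiv\mu_*$. Then, for every $k\ge1$,
\begin{equation}\label{formula}
\lim_{N\to\infty}\lambda_k^N=\Lambda:=\lim_{t\to\infty}\frac1t\log\E|D_yY_t|\,.
\end{equation}
On the other hand, for each $\delta>0$ only $o(N)$ exponents exceed $\lambda+\delta$, where $\lambda:=\lim_{t\to\infty}t^{-1}\E\log|D_yY_t|$ is the top Lyapunov exponent of the limit.
\end{enumerate}
\end{theorem}

A version of \eqref{formula} holds with no assumption on \eqref{PDE}, which may have several equilibria, periodic orbits or more complicated invariant sets. In that generality the formula is valid up to an error that vanishes as $k\to\infty$.

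The reason for \eqref{formula} is as follows. Measure tangent vectors in the norm $\sum_i|v^i|$. If $v$ is spread over many particles, the law of large numbers suggests that this norm grows like the \emph{expectation} of the one-particle derivative. That growth is produced by rare particles, on which $v$ then concentrates. Without interaction, the growth rate would now drop to $\lambda$. With interaction, a concentrated vector transfers a fixed fraction of its norm to the whole population, and the cycle starts again.

There are two obstacles to a proof. First, the tangent dynamics preserve no cone, and the mean-field term, which is of order one, could cancel the growth. We compare two histories of a particle that end at the same point. The mean-field term drops out of the difference of their tangent vectors, and the triangle inequality yields a lower bound. Second, a tangent vector may be partly concentrated, at any scale. We find a scale carrying little weight, steer the finitely many particles above it, and average over those below it. The steering succeeds only with small probability, but a stopping argument shows that failures are cheap compared with the gain from a success.

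\begin{remark}
We use the compactness of the state space and the additivity of the noise throughout. In particular, the ensemble Kalman sampler of \cite{GGH25,GGH26} is not covered. Assumption \ref{ass} excludes translation invariant kernels. We do not obtain a rate of convergence in $N$.
\end{remark}

\subsection{Applications}
\subsubsection{Mean-field Langevin dynamics}
Let $K(x,y)=-\nabla V(x)-\nabla_x\Psi(x,y)$ with $\Psi$ symmetric. We call such kernels \emph{gradient kernels}. The stationary state then concentrates on minimisers of a free energy, see \cite{CGPS20} for their phase transitions. The stability hypothesis is automatic in this case.

\begin{corollary}[Proposition \ref{prop:gradient}]
For a gradient kernel satisfying Assumption \ref{ass} whose free energy has a unique minimiser, \eqref{formula} holds for every $k$.
\end{corollary}

\subsubsection{A Kuramoto-type model}
Let $d\ge2$ and
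\begin{equation}\label{kuramoto}
V(x)=-\beta\sum_{a}\cos x_a-\beta\sum_{a<b}\cos(x_a+x_b)\,,\qquad \Psi(x,y)=-\eps\sum_a\cos(x_a-y_a)\,.
\end{equation}

\begin{corollary}[Proposition \ref{prop:kuramoto}]
For large $\beta$ and $|\eps|<1/d$, the McKean--Vlasov limit has a negative top Lyapunov exponent. If $\eps=0$, then $\lambda_1^N<0$ for all $N$. If $\eps\ne0$, then $\lim_{N\to\infty}\lambda^N_k\ge\Lambda_*$ for every $k$, with $\Lambda_*>0$ independent of $\eps$.
\end{corollary}

Thus the negative exponent that underlies synchronisation theorems for the limit is not inherited by the particle system, however weak the interaction.

\subsection{Overview of the existing literature}
Synchronisation is deduced from a negative top exponent in \cite{Bax91,FGS17}, and transferred to McKean--Vlasov equations in \cite{GGH26}. Positive exponents are much harder to establish. Known results for nonlinear random systems include \cite{BXY17,BBP22}, which use a large expansion or a small dissipation parameter in fixed dimension. The question of large-volume limits of Lyapunov spectra goes back to Ruelle \cite{Rue82}, and Newman \cite{New86} solved it for isotropic random matrices.

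The closest earlier work is in the physics literature. Daido \cite{Dai84} discovered the singular dependence of Lyapunov exponents on weak coupling. For globally coupled systems, Takeuchi, Chat\'e, Ginelli, Politi and Torcini \cite{TCGPT11} predicted a flat bulk spectrum with subextensive bands at its ends. They also predicted a top exponent that exceeds the one-particle exponent by half the diffusion constant of its finite-time fluctuations, which is the Gaussian approximation of $\Lambda$. The picture of rare particles feeding the population through the coupling is theirs. It was re-examined in \cite{VLP21}. These works are heuristic and numerical. First moments also appear in mean-field models of directed polymers \cite{CD90,CMR19}, where the rigorous results concern positive matrices with independent entries. We know of no earlier proof of \eqref{formula}, or of Theorem \ref{thm:informal}(i), for interacting diffusions.

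Moment Lyapunov exponents were developed in \cite{Arn84,BS88}. The inequality $\Lambda\ge0$ on the torus is an instance of the topological obstructions to moment stability in \cite{ER96}. Here we need a strict version that is uniform over time-dependent drifts.

\subsection{Organisation of the paper}
Section \ref{sec:setup} fixes the notation and introduces a decoupled tangent equation. Section \ref{sec:results} contains the assumption and the precise results, which are proved in Section \ref{sec:proofs}. The applications are treated in Section \ref{sec:appl}. Two auxiliary lemmas and the genericity of the assumption are proved in Appendices \ref{app:aux} and \ref{app:generic}.

\section{Set up and preliminaries}\label{sec:setup}
We write $\dd x$ for the normalised Lebesgue measure on $\T^d$, $|\cdot|$ for Euclidean and operator norms, and $\osc f=\sup_{x,x'}|f(x)-f(x')|$. The space $\cP$ of probability measures on $\T^d$ is compact in the Wasserstein distance $\mathcal W_1$. The filtration of the driving noise is $(\cF_t)$. Constants $c,C>0$ depend on $d$ and $K$, and $C_T$ also depends on a time horizon $T$. They never depend on $N$, on $\mu\in\cP$ or on initial positions. Set
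\[
A(x,\mu)=D_xb(x,\mu)\,,\qquad B(x,y)=D_yK(x,y)\,,\qquad L=\sup|D_xK|+\sup|D_yK|\,.
\]
By periodicity, $\int A(x,\mu)\,\dd x=0$ and $\int B(x,y)\,\dd y=0$.

\paragraph{The particle system.} The elliptic diffusion \eqref{particles} has a unique invariant probability measure $\pi_N$, and it is ergodic along every time grid $T\mathbb N$. Let $\Pi_N$ be the law of the empirical measure under $\pi_N$. The derivative $J_t$ of the flow is the solution operator of
\begin{equation}\label{tangent}
\dot v^i_t=A(X^i_t,\mu^N_t)v^i_t+\frac1N\sum_{j=1}^NB(X^i_t,X^j_t)v^j_t\,.
\end{equation}
On $(\R^d)^N$ we use the norm $\|v\|=\sum_i|v^i|$. Both $J_t$ and $J_t^{-1}$ have norm at most $e^{Lt}$, for this norm and for the Euclidean one. The multiplicative ergodic theorem \cite{Arn98} over the stationary process gives deterministic exponents $\lambda_1^N\ge\dots\ge\lambda^N_{Nd}$. Almost surely, $\lambda^N_1+\dots+\lambda^N_k$ is the growth rate of the $k$-th exterior power of $J_t$, and the vectors with growth rate at most $\lambda^N_k$ form a subspace of codimension less than $k$.

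\paragraph{The limit.} Let $S_t$ be the continuous semiflow on $\cP$ generated by \eqref{PDE}. Testing \eqref{PDE} with $D_xK(x,\cdot)$ gives $|A(x,S_t\mu)-A(x,\mu)|\le Ct$. Let $\Phi^\mu_t(y)=D_yY_t$ be the derivative of the solution of \eqref{SDE}, so that $\dot\Phi=A(Y_t,S_t\mu)\Phi$. Define
\[
M_t(\mu)=\sup_{y\in\T^d,\,|e|=1}\E|\Phi^\mu_t(y)e|\,,
\]
which is continuous in $(t,\mu)$. The lift of $y\mapsto Y_t$ to $\R^d$ differs from the identity by a periodic map. Together with the Markov property, this gives
\begin{equation}\label{Mbasic}
\int\Phi^\mu_t(y)\,\dd y=\mathrm{Id}\,,\qquad 1\le M_t(\mu)\le e^{Lt}\,,\qquad M_{t+s}(\mu)\le M_t(\mu)M_s(S_t\mu)\,.
\end{equation}
For an $S$-invariant probability measure $\Pi$ on $\cP$, the \emph{moment exponent} is
\[
\Lambda(\Pi)=\lim_{t\to\infty}\frac1t\int\log M_t\,\dd\Pi=\inf_{t>0}\frac1t\int\log M_t\,\dd\Pi\,.
\]
For an equilibrium $\mu_*$ we write $\Lambda(\mu_*)=\Lambda(\delta_{\mu_*})$. We write $\lambda(\mu_*)$ for the top Lyapunov exponent of the stationary diffusion \eqref{SDE} with $\mu_t\equiv\mu_*$.

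\paragraph{The decoupled system.} Fix an initial configuration $\mathbf x=(x^1,\dots,x^N)$ with empirical measure $\mu$. Let $Y^i$ solve \eqref{SDE} with $\mu_t=S_t\mu$, noise $W^i$ and $Y^i_0=x^i$. These processes are independent. Let $\Phi^i_{r,t}$ be the derivative of the flow of $Y^i$ from time $r$ to time $t$, and set $J^0_t=\mathrm{diag}(\Phi^i_{0,t})$. Let $\tilde J_t$ be the solution operator of \eqref{tangent} with $(X^i,\mu^N_t)$ replaced by $(Y^i,S_t\mu)$.

\begin{lemma}\label{lem:decouple}
For every $T$, uniformly in $\mathbf x$,
\[
\E\|J_T-\tilde J_T\|\le C_TN^{-1/2}\,,\qquad \E\|J_T-J_T^0\|_{\rm HS}\le C_T\,,\qquad \sup_{t\le T}\E\,\mathcal W_1(\mu^N_t,S_t\mu)\xrightarrow{N\to\infty}0\,.
\]
In particular, every limit point of $(\Pi_N)$ is $S$-invariant.
\end{lemma}

Given $\mu$, a path $\gamma$ in $\T^d$, a vector $w\in\R^d$ and a time-dependent vector field $h$, let $U_t(\gamma;w,h)$ solve
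\begin{equation}\label{forced}
\dot U_t=A(\gamma_t,S_t\mu)U_t+h_t(\gamma_t)\,,\qquad U_0=w\,.
\end{equation}
It is linear in $(w,h)$. With $|h|_T=\sup_{t\le T}\|h_t\|_{C^1}$, Gr\"onwall's inequality gives, for $t\le T$,
\begin{equation}\label{Ubounds}
|U_t(\gamma)|\le C_T(|w|+\|h\|_\infty)\,,\qquad |U_t(\gamma)-U_t(\gamma')|\le C_T(|w|+|h|_T)\int_0^T\dist(\gamma_r,\gamma'_r)\,\dd r\,.
\end{equation}
The coordinates of $v_t=\tilde J_tv$ satisfy
\begin{equation}\label{field}
v^i_t=U_t(Y^i;v^i,h^v/N)\,,\qquad\text{where}\quad h^v_t(x)=\sum_{j}B(x,Y^j_t)v^j_t\,.
\end{equation}
On $[0,T]$, each spatial derivative of $h^v$ is bounded by a constant times $\|v\|$. Let $\xi_j-1$ be the $\frac13$-H\"older seminorm of $Y^j$ on $[0,T]$, and put $\Xi(v)=\sum_j\xi_j(|v^j|+\|v\|/N)$. By \eqref{Ubounds},
\begin{equation}\label{holder}
\|h^v_t-h^v_r\|_\infty\le C_T|t-r|^{1/3}\,\Xi(v)\,,\qquad \E\,\Xi(v)\le C_T\|v\|\,.
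\end{equation}

Finally, a particle can follow any piecewise constant path and then land anywhere.

\begin{lemma}\label{lem:tube}
For all integers $T,n\ge1$ and all $\eps>0$ there is $q>0$ with the following property. For all $\mu,y$, all step paths $\gamma$ with at most $n$ jumps and all Borel sets $Z\subset\T^d$, the solution of \eqref{SDE} satisfies
\[
\PP\Big(\int_0^T\dist(Y_t,\gamma_t)\,\dd t\le\eps,\ Y_T\in Z\Big)\ge q\int_Z\dd z\,.
\]
Moreover, the density of $Y_T$ is at most $C_T$.
\end{lemma}

\section{Main results}\label{sec:results}
\subsection{Non-degenerate interactions}
\begin{assumption}\label{ass}
For all $\mu\in\cP$ and all unit vectors $e,e'\in\R^d$, the following hold.
\begin{enumerate}[(i)]
\item The function $x\mapsto e'\cdot A(x,\mu)e$ does not vanish identically.
\item There is $y$ such that $x\mapsto B(x,y)e$ is not constant.
\item The function $x\mapsto A(x,\mu)e+\int B(x,y)e\,\mu(\dd y)$ is not constant.
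\end{enumerate}
\end{assumption}

Condition (i) says that the drift can turn tangent vectors in all directions. Condition (ii) says that the other particles feel a displacement of one particle. Condition (iii) excludes rigid translations of the whole population.

\begin{proposition}\label{prop:generic}
Assumption \ref{ass} holds on an open and dense subset of $C^\infty(\T^d\times\T^d;\R^d)$, and on an open and dense subset of the gradient kernels.
\end{proposition}

Since $A$ has mean zero and $\cP$ is compact, condition (i) is equivalent to
\begin{equation}\label{c0}
c_0:=\min_{\mu\in\cP,\ |e|=|e'|=1}\ \max_x\ e'\cdot A(x,\mu)e>0\,.
\end{equation}

\subsection{The moment exponent of the McKean--Vlasov SDE}
\begin{theorem}\label{thm:moment}
Let Assumption \ref{ass}(i) hold. Then, for all $\mu,y$, all $s,t\ge0$ and all unit vectors $e$,
\begin{equation}\label{compare}
\E|\Phi^\mu_t(y)e|\ge cM_t(\mu)\,,\qquad M_{t+s}(\mu)\ge cM_t(\mu)M_s(S_t\mu)\,.
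\end{equation}
If $d=1$, then $\Lambda(\Pi)=0$ for all invariant $\Pi$. If $d\ge2$, there is $\Lambda_*>0$ such that $M_t(\mu)\ge ce^{\Lambda_*t}$ for all $\mu$ and $t$, so that $\Lambda(\Pi)\ge\Lambda_*$ for all invariant $\Pi$. The constants depend only on $d$, a lower bound for $c_0$ and upper bounds for $K$ and its derivatives.
\end{theorem}

\subsection{Lyapunov exponents of the particle system}
For a distribution $\rho$ on $\T^d$ we write $b(x,\rho)=\langle\rho,K(x,\cdot)\rangle$.

\begin{definition}\label{def:stable}
An invariant measure $\Pi$ is \emph{linearly stable} if for every $\delta>0$ there is $C_\delta$ with the following property. For all $\mu\in\supp\Pi$ and $g\in C^1(\T^d;\R^d)$, the solution of the linearised equation
\begin{equation}\label{linearised}
\partial_t\rho_t=\Delta\rho_t-\nabla\cdot\big(b(\cdot,S_t\mu)\rho_t+b(\cdot,\rho_t)S_t\mu\big)\,,\qquad\rho_0=-\nabla\cdot(g\mu)\,,
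\end{equation}
satisfies $\|b(\cdot,\rho_t)\|_{C^1}\le C_\delta e^{\delta t}\|g\|_{C^1}$ for all $t\ge0$.
\end{definition}

This only excludes exponential growth, so neutral directions are allowed.

\begin{theorem}[The edge of the spectrum]\label{thm:edge}
Let Assumption \ref{ass} hold, and let $N\to\infty$ along a sequence for which $\Pi_N\to\Pi$ weakly.
\begin{enumerate}[(i)]
\item There are numbers $\delta_k\to0$, depending only on $d$ and $K$, such that for every $k\ge1$,
\[
\Lambda(\Pi)\le\liminf_{N}\lambda^N_k\le\limsup_N\lambda^N_k\le\Lambda(\Pi)+\delta_k\,.
\]
\item If $\Pi$ is linearly stable, then $\lim_N\lambda_k^N=\Lambda(\Pi)$ for every $k\ge1$.
\end{enumerate}
\end{theorem}

Every subsequence of $(\Pi_N)$ has a convergent subsequence. Theorems \ref{thm:moment} and \ref{thm:edge}(i) therefore give Theorem \ref{thm:informal}(i) along the full sequence.

\begin{theorem}[The bulk of the spectrum]\label{thm:bulk}
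If $\Pi_N\to\delta_{\mu_*}$, then $\sum_{j=1}^{Nd}\big(\lambda^N_j-\lambda(\mu_*)\big)_+=o(N)$.
\end{theorem}

\begin{remark}
By the entropy formula of Ledrappier and Young \cite{LY88}, the entropy of the random flow \eqref{particles} with respect to the smooth measure $\pi_N$ is $\sum_j(\lambda_j^N)_+$. Under Assumption \ref{ass} with $d\ge2$, it therefore tends to infinity. It is nevertheless $o(N)$ when $\Pi_N\to\delta_{\mu_*}$ and $\lambda(\mu_*)\le0$.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm:moment}}
Put $T_*=\lceil2\pi/c_0\rceil$.

\begin{lemma}\label{lem:steer}
For each $\eps>0$ there is $q>0$ with the following property. Let $e,e'$ be unit vectors, with $e'=e$ if $d=1$. Let $G(z,u)\ge0$ be measurable, and continuous in $u$. Then, for all $\mu$ and $y$,
\[
\E\,G\big(Y_{T_*},\Phi^\mu_{T_*}(y)e\big)\ge q\int\inf_{|u-e'|\le\eps}G(z,u)\,\dd z\,.
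\]
\end{lemma}

\begin{proof}
Let $u_t$, $t\in[0,T_*]$, be a curve on the unit sphere from $e$ to $e'$ with speed at most $c_0/2$. We construct a path $\gamma$, constant on intervals of length $s$, such that $U_t=U_t(\gamma;e,0)$ follows $u_t$. Let $\zeta_j=u_{js}-U_{js}$. As long as $|\zeta_j|\le\frac12$, we have $|U_{js}|\ge\frac12$. By \eqref{c0}, there is then a point $x$ with $\zeta_j\cdot A(x,S_{js}\mu)U_{js}\ge\frac{c_0}2|\zeta_j|$. Put $\gamma=x$ on the next interval. Since
\[
\zeta_{j+1}=\zeta_j+(u_{(j+1)s}-u_{js})-sA(x,S_{js}\mu)U_{js}+O(s^2)\,,
\]
we get $|\zeta_{j+1}|^2\le|\zeta_j|^2+Cs^2$. For small $s$ with $T_*/s\in\mathbb N$, the construction thus continues up to time $T_*$, and $|U_{T_*}-e'|\le C\sqrt s\le\eps/2$. The claim follows from Lemma \ref{lem:tube} and \eqref{Ubounds}.
\end{proof}

\paragraph{The bounds \eqref{compare}.} For $t\le T_*$ the first bound is trivial. For the time $T_*+t$, consider the norms $F_z(u)=\E|\Phi_t^{S_{T_*}\mu}(z)u|$, and set $|F_z|=\max_{|u|=1}F_z(u)$. The Markov property and the density bound in Lemma \ref{lem:tube} give
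\[
\E|\Phi^\mu_{T_*+t}(y)e|=\E F_{Y_{T_*}}\big(\Phi_{T_*}^\mu(y)e\big)\,,\qquad M_{T_*+t}(\mu)\le C\int|F_z|\,\dd z\,.
\]
Apply Lemma \ref{lem:steer} with $\eps=1/(2d)$, and let $e'$ run through an orthonormal basis containing $e$. Since $\sum_{e'}F_z(e')\ge|F_z|$, summation yields
\[
d\,\E|\Phi^\mu_{T_*+t}(y)e|\ge \frac q2\int|F_z|\,\dd z\,.
\]
This proves the first bound. The second follows from it by conditioning at time $t$.

If $d=1$, then $\Phi>0$. Hence \eqref{Mbasic} and \eqref{compare} give $cM_t\le1$, and $\Lambda(\Pi)=0$.

\paragraph{Strict positivity.} Let $d\ge2$. Fix $\mu$, an integer $n$ and a unit vector $e_0$. For $0\le j\le n$, put $\nu_j=S_{jT_*}\mu$, $t_j=(n-j)T_*$ and
\[
\psi_j(z,u)=\E|\Phi^{\nu_j}_{t_j}(z)u|\,,\qquad\theta_j(z,u)=\E\big[e_0\cdot\Phi^{\nu_j}_{t_j}(z)u\big]\,,\qquad\alpha_j=\sup_{z,\,u\ne0}\frac{\theta_j(z,u)}{\psi_j(z,u)}\,.
\]
As $\theta_j$ is linear in $u$, we have $|\theta_j|\le\alpha_j\psi_j$ and $\alpha_j\le1$. Thus $G=\alpha_{j+1}\psi_{j+1}-\theta_{j+1}$ is non-negative. Let $M=M_{t_{j+1}}(\nu_{j+1})$, and let $c\le1$ be the constant in \eqref{compare}. If $|e|=1$ and $|u-e|,|u'+e|\le\eps:=c/4$, then
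\[
G(z,u)+G(z,u')\ge\alpha_{j+1}M\big(2c(1-\eps)-2\eps\big)\ge c\,\alpha_{j+1}M\,.
\]
We use the Markov property, Lemma \ref{lem:steer} with $e'=\pm e$, and the bound $\psi_j(y,e)\le e^{LT_*}M$. They give
\[
2\big(\alpha_{j+1}\psi_j-\theta_j\big)(y,e)\ge qc\,\alpha_{j+1}M\ge qce^{-LT_*}\alpha_{j+1}\psi_j(y,e)\,.
\]
Hence $\alpha_j\le(1-c')\alpha_{j+1}$ with $c'>0$. By \eqref{Mbasic},
\[
1=\int\theta_0(y,e_0)\,\dd y\le(1-c')^nM_{nT_*}(\mu)\,.
\]
Intermediate times are covered by \eqref{compare} and $M\ge1$. \qed

\subsection{Proof of Theorem \ref{thm:edge}: the lower bound}
In this subsection $k$ is fixed, and constants may depend on it. The \emph{dispersion} of a pair $(w,h)$ is
\[
\cD(w,h)=\sup_{\gamma,\gamma'}|U_1(\gamma;w,h)-U_1(\gamma';w,h)|\,,
\]
where $\gamma,\gamma'$ range over step paths on $[0,1]$ with at most two jumps. The first part of the next lemma shows that dispersion at time one forces growth, whatever $h$ does afterwards.

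\begin{lemma}\label{lem:dispersion}
\begin{enumerate}[(i)]
\item For every $\eps>0$ there is $c_\eps>0$ such that, for all $T\ge1$, all $\mu,y,w$ and all deterministic $h$,
\[
\E|U_T(Y;w,h)|\ge c_\eps M_T(\mu)\big(\cD(w,h)-\eps(|w|+|h|_1)\big)\,.
\]
\item Let $I\subset[0,s]\subset[0,1]$ be an interval, and let $\bar h_I$ be the time average of $h$ over $I$. Then
\[
\cD(w,h)\ge e^{-L}|I|\Big(\osc\big[A(\cdot,\mu)w+\bar h_I\big]-Cs(|w|+|h|_1)\Big)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the Markov property, $\E|U_T|=\E\,G(Y_1,U_1)$. Here $G(z,u)$ is the expected norm at time $T$ of the solution of \eqref{forced} along $Y$, restarted at time one from $(z,u)$. The difference of two solutions with the same $z$ and the same noise solves the homogeneous equation. The triangle inequality, \eqref{compare} and \eqref{Mbasic} therefore give
\[
G(z,u)+G(z,u')\ge\E\big|\Phi_{T-1}^{S_1\mu}(z)(u-u')\big|\ge cM_T(\mu)|u-u'|\,.
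\]
Let $r=\frac\eps2(|w|+|h|_1)$. By Lemma \ref{lem:tube} and \eqref{Ubounds}, there is $q=q(\eps)>0$ such that each admissible $\gamma$ satisfies
\[
\E|U_T|\ge q\int\inf_{|u-U_1(\gamma)|\le r}G(z,u)\,\dd z\,.
\]
Add these inequalities for $\gamma$ and $\gamma'$, and take the supremum.

(ii) Let $\gamma=x$ and $\gamma'=x'$ on $I$, and let both equal a fixed point $x_0$ elsewhere. On $[0,s]$ we have $U=w+O(s(|w|+|h|_1))$ and $A(\cdot,S_t\mu)=A(\cdot,\mu)+O(s)$. At the right endpoint of $I$, the two solutions thus differ by
\[
|I|\Big(A(x,\mu)w+\bar h_I(x)-A(x',\mu)w-\bar h_I(x')+O\big(s(|w|+|h|_1)\big)\Big)\,.
\]
Afterwards the difference solves the homogeneous equation, and it shrinks at most by the factor $e^{-L}$.
\end{proof}

For a configuration $\mathbf x$ with empirical measure $\mu$, define the seminorms $\omega_i(v)=\osc[A(\cdot,\mu)v^i+h_0^v/N]$.

\begin{lemma}\label{lem:static}
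There are $c_1,C_1>0$ such that $\omega_i(v)\le C_1(|v^i|+\|v\|/N)$ and $\sum_i\omega_i(v)\ge c_1\|v\|$. Moreover, there are $c_2>0$ and points $y_1,\dots,y_p$ such that
\begin{equation}\label{points}
\max_{a,b}\,\osc\big[(B(\cdot,y_a)-B(\cdot,y_b))w\big]\ge c_2|w|\,,\qquad w\in\R^d\,.
\end{equation}
\end{lemma}

\begin{proof}
The upper bound is clear. By \eqref{c0}, $c_0|v^i-v^j|\le\omega_i(v)+\omega_j(v)$. Let $\bar v\in(\R^d)^N$ have all its coordinates equal to the average of the $v^i$. Averaging over $j$ gives $\|v-\bar v\|\le C\sum_i\omega_i(v)$. By Assumption \ref{ass}(iii) and compactness,
\[
c\|\bar v\|\le\sum_i\omega_i(\bar v)\le\sum_i\omega_i(v)+C\|v-\bar v\|\,.
\]
These two bounds prove the lower bound.

For a unit vector $w$, Assumption \ref{ass}(ii) provides $x,x'$ such that $y\mapsto(B(x,y)-B(x',y))w$ is not zero. This function has mean zero, so it is not constant. Compactness of the sphere gives \eqref{points}.
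\end{proof}

For a $k$-dimensional subspace $\cV\subset(\R^d)^N$, put $m(J|\cV)=\min\{\|Jv\|:v\in\cV,\ \|v\|=1\}$. Then
\begin{equation}\label{supermult}
m(J'J|\cV)\ge m(J'|J\cV)\,m(J|\cV)\,.
\end{equation}
By Auerbach's lemma, $\cV$ has a basis of unit vectors $v_1,\dots,v_k$ in which the coefficients of every unit vector have modulus at most one. Define the \emph{weights} $a_i=\sum_{l}|v_l^i|$, and relabel the particles so that $a_1\ge a_2\ge\dots$. Then $\sum_ia_i=k$, and $|v^i|\le a_i$ for all unit $v\in\cV$. Set $\kappa=c_1/(8C_1)$.

\begin{proposition}\label{prop:growth}
For every $n\ge1$ there are $q_n,\sigma_n>0$ with the following property. For all $T\ge1$ and $\eta\in(0,1)$ there are $n'>n$ and $N_0$ such that, whenever $N\ge N_0$ and $(\mathbf x,\cV)$ satisfies
\begin{equation}\label{gap}
\sum_{n<i\le n'}a_i\le\kappa\,,
\end{equation}
there are events $\Omega_0\in\cF_1$ and $\Omega_1$ with $\PP(\Omega_0)\ge q_n$, $\PP(\Omega_1)\ge1-\eta$ and
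\[
m(J_T|\cV)\ge\sigma_nM_T(\mu)\qquad\text{on }\Omega_0\cap\Omega_1\,.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: steering the heavy particles.} Let $s\in(0,1)$, to be chosen depending on $n$. Divide $[0,s]$ into $np+1$ intervals of equal length $\ell$, labelled $I_0$ and $I_{j,a}$ for $j\le n$ and $a\le p$. For $j\le n$, let $\gamma^j$ equal $y_a$ on $I_{j,a}$ and $x^j$ at all other times. Let $\Omega_0$ be the event that
\[
\int_0^1\dist(Y^j_t,\gamma^j_t)\,\dd t\le\ell\sqrt s\quad(j\le n)\,,\qquad\sum_{i>n}a_i\sup_{t\le s}\dist(Y^i_t,x^i)\le C\sqrt s\,.
\]
By Markov's inequality, we can choose $C$ so that the last condition has probability at least $\frac12$. Lemma \ref{lem:tube} and independence give $\PP(\Omega_0)\ge q_n>0$.

Let $v\in\cV$ be a unit vector, and write $h=h^v$. We have $\|v_t-v\|\le Cs$ for $t\le s$, and $|v^i|\le a_i$. Hence, on $\Omega_0$ and uniformly in space,
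\begin{equation}\label{averages}
\bar h_{I_0}=h_0+O(\sqrt s)\,,\qquad\bar h_{I_{j,a}}=h_0+\big(B(\cdot,y_a)-B(\cdot,x^j)\big)v^j+O(\sqrt s)\,.
\end{equation}
The implied constants do not depend on $n$.

\textbf{Step 2: dispersion of the light particles.} Let $n'>n$ satisfy \eqref{gap}, and let $N\ge2n'$ be so large that $C_1n'/N\le c_1/4$. We bound
\[
\Sigma(v)=\sum_{i>n'}\cD(v^i,h^v/N)
\]
from below on $\Omega_0$. Note that $\sum_i(|v^i|+|h^v|_1/N)\le C$.

Suppose first that $\sum_{i\le n}|v^i|\le\kappa$. By Lemma \ref{lem:static} and \eqref{gap},
\[
\sum_{i>n'}\omega_i(v)\ge c_1-C_1(2\kappa+n'/N)\ge c_1/2\,.
\]
Lemma \ref{lem:dispersion}(ii) with $I=I_0$, together with \eqref{averages}, gives $\Sigma(v)\ge e^{-L}\ell(c_1/2-C\sqrt s)$.

Otherwise, $|v^j|\ge\kappa/n$ for some $j\le n$. By \eqref{points} and \eqref{averages}, there are $a,b$ with
\[
\osc\big[\bar h_{I_{j,a}}-\bar h_{I_{j,b}}\big]\ge c_2\kappa/n-C\sqrt s\,.
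\]
Average the bounds of Lemma \ref{lem:dispersion}(ii) for these two intervals. The term $A(\cdot,\mu)v^i$ is removed by the triangle inequality for $\osc$. Summing over the at least $N/2$ indices $i>n'$ gives $\Sigma(v)\ge e^{-L}\ell\big(c_2\kappa/(4n)-C\sqrt s\big)$.

We now fix $s$ so small that both lower bounds are positive. They depend only on $n$. For deterministic $h$, define
\[
Z(v,h)=\sum_{i>n'}|U_T(Y^i;v^i,h/N)|\,,\qquad z(v,h)=\E Z(v,h)\,.
\]
Apply Lemma \ref{lem:dispersion}(i) with $\eps$ small depending on $n$, and evaluate the deterministic function $z$ at the realised field $h^v$. We obtain $\sigma_n>0$, independent of $T$, $n'$ and $N$, such that
\begin{equation}\label{meanbound}
z(v,h^v)\ge3\sigma_nM_T(\mu)\qquad\text{on $\Omega_0$, for all unit }v\in\cV\,.
\end{equation}

\textbf{Step 3: a uniform law of large numbers.} For unit $v\in\cV$ we have $\Xi(v)\le\sum_l\Xi(v_l)$. By \eqref{holder} and the Arzel\`a--Ascoli theorem, there is a compact set $\mathcal H\subset C([0,T]\times\T^d;\R^d)$, depending on $T$ and $\eta$, which contains $h^v$ for all unit $v\in\cV$ with probability at least $1-\eta/3$.

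By \eqref{Ubounds}, both $Z$ and $z$ are $C_T$-Lipschitz with respect to $\|v\|+\|h\|_\infty$. To obtain $|Z-z|\le\sigma_n$ for all unit $v\in\cV$ and all $h\in\mathcal H$, it thus suffices to have $|Z-z|\le\sigma_n/2$ on a finite net. The size of this net does not depend on $n'$, $N$, $\mathbf x$ or $\cV$. At each point of the net, $Z$ is a sum of independent terms bounded by $C_{T,\eta}(a_i+1/N)$, and $a_i\le k/n'$ for $i>n'$. Hence $\operatorname{Var}Z\le C_{T,\eta}/n'$. By Chebyshev's inequality, we can choose $n'$ so that the uniform bound fails with probability at most $\eta/3$.

Finally, for $N\ge N_0$, Lemma \ref{lem:decouple} gives $\|J_T-\tilde J_T\|\le\sigma_n$ with probability at least $1-\eta/3$. Let $\Omega_1$ be the intersection of these three events. On $\Omega_0\cap\Omega_1$, \eqref{field}, \eqref{meanbound} and $M_T\ge1$ yield
\[
\|J_Tv\|\ge Z(v,h^v)-\sigma_n\ge z(v,h^v)-2\sigma_n\ge\sigma_nM_T(\mu)
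\]
for all unit $v\in\cV$.
\end{proof}

\paragraph{A stopping rule.} Fix $\eps>0$. For $T_0\ge1$, put $f=T_0^{-1}\log M_{T_0}$. This function is continuous, $0\le f\le L$, and $\int f\,\dd\Pi\ge\Lambda(\Pi)$. Split $[0,t]$ at the points $r+jT_0$, apply \eqref{compare}, and average over $r\in[0,T_0]$. For $T_0$ large enough, this gives
\begin{equation}\label{additive}
\log M_t(\mu)\ge\int_0^tf(S_r\mu)\,\dd r-\eps t-C_\eps\qquad\text{for all }\mu,t\,.
\end{equation}
Define
\[
R_t=\log m(J_t|\cV)-\int_0^tf(\mu^N_r)\,\dd r+2\eps t\,,
\]
and note that $R_t\ge-2Lt$. We claim that, for all large $N$ and every $(\mathbf x,\cV)$, there is a stopping time $\tau\ge1$ with $\E R_\tau\ge1$, which is bounded by a constant independent of $N,\mathbf x,\cV$.

Given $n$, choose $T=T(n)\ge1$ with
\[
\tfrac12q_n\big(\eps T+\log\sigma_n-C_\eps-1\big)\ge2L+2\,.
\]
Put $\eta=\min\{q_n/4,1/(4LT)\}$, and let $n'(n)$ be given by Proposition \ref{prop:growth}. Define $n_1=1$ and $n_{l+1}=n'(n_l)$. The weights sum to $k$, so \eqref{gap} holds with $(n,n')=(n_l,n_{l+1})$ for some $l\le\lceil k/\kappa\rceil$. With this $n$, set $\tau=T$ on $\Omega_0$ and $\tau=1$ otherwise.

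By Lemma \ref{lem:decouple}, for large $N$ the event
\[
\Omega_2=\Big\{\int_0^T|f(\mu^N_r)-f(S_r\mu)|\,\dd r\le1\Big\}
\]
has probability at least $1-\eta$. On $\Omega_0\cap\Omega_1\cap\Omega_2$, Proposition \ref{prop:growth} and \eqref{additive} give $R_T\ge\eps T+\log\sigma_n-C_\eps-1$. This intersection has probability at least $q_n/2$. Therefore
\[
\E R_\tau\ge(2L+2)-2\eta\cdot2LT-2L\ge1\,.
\]
Only finitely many values of $n$ occur, so the claim follows.

\paragraph{Iteration.} Fix such an $N$. Each $\tau$ above is a function of the noise on $[0,1]$. For a fixed noise path, $R_t$ is continuous in $(\mathbf x,\cV)$. Hence the same $\tau$ satisfies $\E R_\tau\ge0$ on a neighbourhood of $(\mathbf x,\cV)$. The space of pairs $(\mathbf x,\cV)$ is compact, so a finite cover gives a measurable rule with $\E R_\tau\ge0$ everywhere.

Start from $\mathbf x\sim\pi_N$ and any $\cV$, and apply this rule repeatedly to the current configuration and the current subspace $J_t\cV$. This produces stopping times $\tau_j\ge j$. By the strong Markov property, the rewards $R_\tau$ of the successive rounds are bounded and have non-negative conditional expectations. By \eqref{supermult}, $R_{\tau_j}$ is at least the sum of the first $j$ rewards. The strong law for bounded martingale differences gives $\liminf_jR_{\tau_j}/\tau_j\ge0$ almost surely.

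Almost surely, $\cV$ contains a non-zero vector with growth rate at most $\lambda^N_k$. Birkhoff's theorem now shows that
\[
\lambda^N_k\ge\int f\,\dd\Pi_N-2\eps\,.
\]
Letting $N\to\infty$ and then $\eps\to0$ proves $\liminf_N\lambda^N_k\ge\Lambda(\Pi)$. \qed

\subsection{Proof of Theorem \ref{thm:edge}: the upper bounds}
Here constants do not depend on $k$. We use the following consequence of the martingale strong law and Birkhoff's theorem. Suppose that the increments of an adapted process over the intervals $[jT,(j+1)T]$ are bounded, with conditional expectations at most $F(\mu^N_{jT})$. Then its upper linear growth rate along $T\mathbb N$ is almost surely at most $T^{-1}\int F\,\dd\Pi_N$.

\paragraph{The general bound.} For a $k$-dimensional subspace $\cV$, define
\[
\det(J|\cV)=\frac{\vol\{v\in\cV:\|v\|\le1\}}{\vol\{v\in\cV:\|Jv\|\le1\}}\,.
\]
This quantity is multiplicative. For fixed $N$ it is comparable to the Euclidean Jacobian, so $\lambda^N_1+\dots+\lambda^N_k$ is the largest growth rate of $\det(J_t|\cV)$ among the coordinate subspaces $\cV$.

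Fix $T\ge1$. By \eqref{field} and \eqref{Ubounds}, $\|\tilde J_Tv-J_T^0v\|\le C_T\|h^v\|_\infty$. Let $\ell_1(v),\dots,\ell_r(v)$ be the components of $h^v$ at the points of a grid in $[0,T]\times\T^d$. By \eqref{holder}, we can choose the grid, depending only on $T$, so that
\[
\|\tilde J_Tv-J_T^0v\|\le C_T\max_a|\ell_a(v)|+\mathsf p_0(v)\,,
\]
where $\mathsf p_0$ is a small multiple of $\Xi$ with $\E\,\mathsf p_0(v)\le\|v\|$. Consider the random norm
\[
\mathsf p(v)=\|v\|+\|J^0_Tv\|+\mathsf p_0(v)+\|(J_T-\tilde J_T)v\|\,.
\]
For large $N$, we have $\E\,\mathsf p(v)\le4M_T(\mu)\|v\|$. Also, with $C_T\ge1$,
\[
\|J_Tv\|\le\mathsf p(v)+C_T\max_a|\ell_a(v)|\,,\qquad|\ell_a(v)|\le C_T\,\mathsf p(v)\,.
\]
By Brunn's theorem, the volume of parallel sections of a symmetric convex body decreases with the distance from the origin. Intersecting such a body with a central slab of relative width $w\le1$ therefore retains at least the fraction $w$ of its volume. Applying this to the $r$ slabs $|\ell_a|\le1/C_T$ gives, within $\cV$,
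\[
\vol\{\|J_Tv\|\le2\}\ge C_T^{-2r}\vol\{\mathsf p\le1\}\,.
\]
Let $\varsigma$ be the normalised cone measure on the unit sphere of $(\cV,\|\cdot\|)$. By polar coordinates and Jensen's inequality,
\[
\frac{\vol\{\mathsf p\le1\}}{\vol\{\|v\|\le1\}}=\int\mathsf p^{-k}\,\dd\varsigma\ge\Big(\int\mathsf p\,\dd\varsigma\Big)^{-k}\,.
\]
Another application of Jensen's inequality yields
\[
\E\log\det(J_T|\cV)\le k\log(8M_T(\mu))+C_T\qquad\text{for all }(\mathbf x,\cV)\,.
\]
Moreover, \eqref{compare} implies $\int\log(cM_T)\,\dd\Pi\le T\Lambda(\Pi)$. Consequently,
\[
\limsup_N\lambda^N_k\le\limsup_N\frac1k\sum_{j\le k}\lambda_j^N\le\Lambda(\Pi)+\frac CT+\frac{C_T}k\,.
\]
This proves (i), with $\delta_k=\inf_{T\ge1}(C/T+C_T/k)$.

\paragraph{The linearly stable case.} It suffices to bound $\lambda_1^N$. Let $\|v\|=1$. Variation of constants in \eqref{field} gives
\begin{equation}\label{voc}
v^j_t=\Phi^j_{0,t}v^j+\frac1N\int_0^t\Phi^j_{r,t}h^v_r(Y^j_r)\,\dd r\,.
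\end{equation}
Hence $h^v_t=g_t+\int_0^t\Gamma^N_{t,r}h^v_r\,\dd r$, where
\[
g_t=\sum_jB(\cdot,Y^j_t)\Phi^j_{0,t}v^j\,,\qquad\Gamma^N_{t,r}g=\frac1N\sum_jB(\cdot,Y^j_t)\Phi^j_{r,t}\,g(Y^j_r)\,.
\]
Note that $\E\|g_t\|_{C^1}\le CM_t(\mu)$. Let $P_{r,t}$ be the transition operators of \eqref{SDE}. The average of the laws of the $Y^j_r$ is $S_r\mu$. Thus $\Gamma_{t,r}=\E\Gamma^N_{t,r}$ is given by
\[
\Gamma_{t,r}g(x)=\int D\big[P_{r,t}K(x,\cdot)\big]g\;\dd S_r\mu=b\big(x,-P^*_{r,t}\nabla\cdot(g\,S_r\mu)\big)\,.
\]
This formula makes sense for all $\mu\in\cP$. Let $Q_{t,r}=\Gamma_{t,r}+\int_r^t\Gamma_{t,s}Q_{s,r}\,\dd s$ be the resolvent kernel on $C^1$. It depends continuously on $\mu$. Duhamel's formula for \eqref{linearised} shows that $Q_{t,r}g=b(\cdot,\rho_{t-r})$, where $\rho$ solves \eqref{linearised} with $S_r\mu$ in place of $\mu$. The support of $\Pi$ is forward invariant, so $\|Q_{t,r}\|\le C_\delta e^{\delta(t-r)}$ for $\mu\in\supp\Pi$.

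Fix a Sobolev space $H^\alpha\subset C^1$. On $H^\alpha$, $\Gamma^N_{t,r}$ is an average of $N$ independent operators with Hilbert--Schmidt norm at most $C_T$. Therefore $\E\|\Gamma^N_{t,r}-\Gamma_{t,r}\|_{\rm HS}\le C_TN^{-1/2}$. Since $\|h^v_r\|_{H^\alpha}\le C_T$, we obtain
\[
\E\|h^v_t\|_{C^1}\le H_t(\mu)+C_TN^{-1/2}\,,\qquad H_t(\mu):=CM_t(\mu)+C\int_0^t\|Q_{t,r}\|M_r(\mu)\,\dd r\,.
\]
Insert this into \eqref{voc}, condition the integrand on $\cF_r$, and use Lemma \ref{lem:decouple}. This gives
\[
\E\|J_Tv\|\le\Theta_T(\mu)+C_TN^{-1/2}\,,\qquad\Theta_T(\mu):=M_T(\mu)+\int_0^TM_{T-r}(S_r\mu)H_r(\mu)\,\dd r\,.
\]
The function $\Theta_T$ is continuous and at least one. By Jensen's inequality and the averaging principle above, applied to $\log\|J_tv\|$ for each basis vector $v$,
\[
\limsup_N\lambda_1^N\le\frac1T\int\log\Theta_T\,\dd\Pi\,.
\]
By \eqref{compare} and $M\ge1$, we have $M_{T-t}(S_t\mu)M_r(\mu)\le CM_T(\mu)$ for $r\le t\le T$. Hence $\Theta_T\le C_\delta'(1+T)^2e^{\delta T}M_T$ on $\supp\Pi$. Letting $T\to\infty$ and then $\delta\to0$ proves (ii). \qed

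\subsection{Proof of Theorem \ref{thm:bulk}}
Write $\lambda=\lambda(\mu_*)$, and let $s_j(\cdot)$ denote the singular values in decreasing order. By subadditivity for exterior powers, $T\sum_{j\le k}\lambda^N_j\le\E\sum_{j\le k}\log s_j(J_T)$ for all $k$ and $T$, where $\mathbf x\sim\pi_N$. Hence
\[
\sum_j(\lambda^N_j-\lambda)_+\le\frac1T\,\E\sum_j\big(\log s_j(J_T)-\lambda T\big)_+\,.
\]
The singular values of $J_T$ and $J_T^0$ are at least $e^{-LT}$. Mirsky's inequality states that
\[
\sum_j|s_j(J_T)-s_j(J^0_T)|^2\le\|J_T-J_T^0\|^2_{\rm HS}\,.
\]
By Lemma \ref{lem:decouple}, replacing $J_T$ with the block diagonal matrix $J^0_T$ therefore costs at most $C_T\sqrt N$. Since $\Pi_N\to\delta_{\mu_*}$, we obtain
\[
\limsup_N\frac1N\sum_j(\lambda^N_j-\lambda)_+\le d\int\E\Big(\frac1T\log|\Phi^{\mu_*}_T(y)|-\lambda\Big)_+\mu_*(\dd y)\,.
\]
The stationary diffusion \eqref{SDE} is ergodic. By Kingman's theorem, the right hand side tends to zero as $T\to\infty$. \qed

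\section{Applications}\label{sec:appl}
\subsection{Mean-field Langevin dynamics}
For a gradient kernel, write $\Psi\rho=\int\Psi(\cdot,y)\rho(\dd y)$, and define the free energy
\[
\mathfrak F(\mu)=\int\mu\log\mu\,\dd x+\int\Big(V+\frac12\Psi\mu\Big)\dd\mu\,.
\]

\begin{proposition}\label{prop:gradient}
Let $K$ be a gradient kernel satisfying Assumption \ref{ass}. Every limit point $\Pi$ of $(\Pi_N)$ is supported on the minimisers of $\mathfrak F$. Along the corresponding subsequence,
\[
\lambda^N_k\to\int\Lambda(\mu)\,\Pi(\dd\mu)\qquad\text{for every }k\,.
\]
\end{proposition}

\begin{proof}
The density of $\pi_N$ is proportional to $\exp\big(-N\int(V+\frac12\Psi\mu^N)\,\dd\mu^N\big)$. By Sanov's theorem and Varadhan's lemma \cite{DZ98}, $\Pi_N$ satisfies a large deviation principle with rate function $\mathfrak F-\min\mathfrak F$. This gives the first claim.

A minimiser satisfies $\mu\propto e^{-V-\Psi\mu}$, so it is a smooth positive equilibrium. Its second variation
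\[
\mathcal Q(\rho)=\int\frac{\rho^2}\mu\,\dd x+\int\rho\,\Psi\rho\,\dd x
\]
is non-negative on functions of mean zero. At $\mu$, equation \eqref{linearised} reads $\partial_t\rho=\nabla\cdot\big(\mu\nabla(\rho/\mu+\Psi\rho)\big)$. Let $\|\rho\|^2_{-1}=\int|\nabla\phi|^2\,\dd\mu$, where $-\nabla\cdot(\mu\nabla\phi)=\rho$. Integration by parts gives $\frac{\dd}{\dd t}\|\rho_t\|_{-1}^2=-2\mathcal Q(\rho_t)\le0$. Thus
\[
\|b(\cdot,\rho_t)\|_{C^1}\le C\|\rho_t\|_{-1}\le C\|\rho_0\|_{-1}\le C\|g\|_\infty\,.
\]
So $\Pi$ is linearly stable, and Theorem \ref{thm:edge}(ii) applies. Finally, $\Lambda(\Pi)=\int\Lambda(\mu)\,\Pi(\dd\mu)$ by dominated convergence.
\end{proof}

\subsection{A Kuramoto-type model}
Let $\se_1,\dots,\se_d$ be the standard basis of $\R^d$.

\begin{proposition}\label{prop:kuramoto}
Consider \eqref{kuramoto} with $d\ge2$ and $\beta$ sufficiently large. For $|\eps|<1/d$, the free energy has a unique minimiser $\mu_*$, and $\lambda(\mu_*)<0$. If $\eps=0$, then $\lambda^N_1=\lambda(\mu_*)$ for all $N$. If $\eps\neq0$, then $\lambda^N_k\to\Lambda(\mu_*)\ge\Lambda_*$ for every $k$, where $\Lambda_*>0$ depends only on $d$ and $\beta$.
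\end{proposition}

\begin{proof}
Let $\beta>1$ and $|\eps|\le1/d$. For every $\mu$, the Fourier coefficients of $A(\cdot,\mu)$ at $\zeta=\se_a$ and at $\zeta=\se_a+\se_b$, $a<b$, are non-zero multiples of $\zeta\otimes\zeta$. These matrices span the symmetric matrices, and $e\otimes e'+e'\otimes e\ne0$ for unit vectors $e,e'$. So Assumption \ref{ass}(i) holds. By compactness, $c_0$ is bounded below uniformly in $\eps$. Condition (ii) holds for $\eps\ne0$. The function in (iii) equals $-D^2V(x)e$, which is not constant.

For any positive density $\mu$ and $\rho\neq0$, the Cauchy--Schwarz inequality gives $\mathcal Q(\rho)\ge(1-d|\eps|)\|\rho\|_{L^1}^2$. Hence $\mathfrak F$ has a unique minimiser if $|\eps|<1/d$. For $\eps\neq0$, Proposition \ref{prop:gradient} and Theorem \ref{thm:moment} give the assertion on $\lambda_k^N$. For $\eps=0$, the particles are independent.

Since $A$ is symmetric, $\lambda(\mu_*)$ is at most the $\mu_*$-average of the largest eigenvalue of $A(\cdot,\mu_*)=-D^2V+O(1)$. As $\beta\to\infty$, $\mu_*$ concentrates at the unique minimum $0$ of $V$, uniformly in $\eps$. There $D^2V(0)\ge\beta\,\mathrm{Id}$. Hence $\lambda(\mu_*)\le-\beta+o(\beta)$.
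\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lem:decouple} and \ref{lem:tube}}\label{app:aux}
\begin{proof}[Proof of Lemma \ref{lem:decouple}]
Let $\nu_t$ be the empirical measure of the $Y^i_t$. Both $\E\nu_t$ and $S_t\mu$ solve the linear Fokker--Planck equation with drift $b(\cdot,S_t\mu)$ and initial datum $\mu$, so they coincide. By independence, each Fourier coefficient of $\nu_t$ has variance at most $1/N$. Hence $\E\,\mathcal W_1(\nu_t,S_t\mu)\to0$ uniformly. Since $K$ is smooth, we also get
\[
\E\,\mathcal E\le C_TN^{-1/2}\,,\qquad\text{where}\quad\mathcal E=\int_0^T\|b(\cdot,\nu_t)-b(\cdot,S_t\mu)\|_{C^1}\,\dd t\,.
\]
The noise cancels in $X^i-Y^i$, and Gr\"onwall's inequality gives $\max_i\sup_{t\le T}\dist(X^i_t,Y^i_t)\le C_T\mathcal E$. This proves the third assertion.

It follows that the coefficient matrices of the equations for $J$ and $\tilde J$ differ by at most $C_T\mathcal E$ in the time integral of the operator norm. For $J$ and $J^0$, they differ by at most $C_T(1+\sqrt N\mathcal E)$ in the time integral of the Hilbert--Schmidt norm, because the blocks of the interaction matrix are $O(1/N)$. Duhamel's formula gives the first two assertions.

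Finally, for continuous $F:\cP\to\R$, stationarity yields
\[
\int F\,\dd\Pi_N=\E F(\mu^N_t)=\int F\circ S_t\,\dd\Pi_N+o(1)\,.
\]
So limit points of $(\Pi_N)$ are invariant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tube}]
Choose $s\in(0,\frac12]$ with $s\operatorname{diam}\T^d\le\eps/2$. For the process $y+\sqrt2W$, the event that its distance to $\gamma$ has integral less than $\eps/2$ over $[0,T-s]$ has positive probability. This probability is lower semicontinuous in $(y,\gamma)$. Step paths with at most $n$ jumps form a compact set in $L^1$, so it is bounded below. Since the drift is bounded, Girsanov's theorem and the Cauchy--Schwarz inequality transfer the lower bound to $Y$, uniformly in $\mu$.

By Aronson's estimates \cite{Aro68}, the transition density of \eqref{SDE} over a fixed positive time is bounded above and below by positive constants. These depend only on that time, on $d$ and on $\sup|K|$. Applying this on $[T-s,T]$ proves both claims.
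\end{proof}

\section{Proof of Proposition \ref{prop:generic}}\label{app:generic}
Each condition in Assumption \ref{ass} says that a certain function is positive on a compact set of parameters $(\mu,e,e')$. This function is jointly continuous in the parameters and in $K\in C^1$. So the assumption is open.

For density, we may suppose that $K$ is a trigonometric polynomial whose frequencies have all entries less than $n$ in modulus. In the gradient case, we approximate $V$ and $\Psi$ instead. For small $\delta\ne0$, add to $K$ the gradient kernel associated with
\[
V_0(x)=\delta\sum_{a\le b}\cos\big(2n(x_a+x_b)\big)\,,\qquad\Psi_0(x,y)=\delta\sum_a\cos\big(n(x_a-y_a)\big)\,.
\]
For every $\mu$, the Fourier coefficients of $A(\cdot,\mu)$ and of $A(\cdot,\mu)+\int B(\cdot,y)\mu(\dd y)$ at $\zeta=2n(\se_a+\se_b)$ are now non-zero multiples of $\zeta\otimes\zeta$. These matrices span the symmetric matrices, which gives (i) and (iii). The Fourier coefficient of $B(\cdot,y)$ at $n\se_a$ is a non-zero multiple of $\se_a\otimes\se_a$, which gives (ii). \qed

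\begin{thebibliography}{TCGPT11}
\bibitem[Arn84]{Arn84} L.~Arnold. A formula connecting sample and moment stability of linear stochastic systems. \emph{SIAM J. Appl. Math.} 44 (1984).
\bibitem[Arn98]{Arn98} L.~Arnold. \emph{Random Dynamical Systems}. Springer, 1998.
\bibitem[Aro68]{Aro68} D.~G. Aronson. Non-negative solutions of linear parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968).
\bibitem[Bax91]{Bax91} P.~H. Baxendale. Statistical equilibrium and two-point motion for a stochastic flow of diffeomorphisms. In \emph{Spatial Stochastic Processes}, Birkh\"auser, 1991.
\bibitem[BBP22]{BBP22} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith. A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations. \emph{Invent. Math.} 227 (2022).
\bibitem[BS88]{BS88} P.~H. Baxendale and D.~W. Stroock. Large deviations and stochastic flows of diffeomorphisms. \emph{Probab. Theory Related Fields} 80 (1988).
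\bibitem[BXY17]{BXY17} A.~Blumenthal, J.~Xue and L.-S. Young. Lyapunov exponents for random perturbations of some area-preserving maps including the standard map. \emph{Ann. of Math.} 185 (2017).
\bibitem[CD90]{CD90} J.~Cook and B.~Derrida. Lyapunov exponents of large, sparse random matrices and the problem of directed polymers with complex random weights. \emph{J. Stat. Phys.} 61 (1990).
\bibitem[CGPS20]{CGPS20} J.~A. Carrillo, R.~S. Gvalani, G.~A. Pavliotis and A.~Schlichting. Long-time behaviour and phase transitions for the McKean--Vlasov equation on the torus. \emph{Arch. Ration. Mech. Anal.} 235 (2020).
\bibitem[CMR19]{CMR19} F.~Comets, G.~Moreno and A.~F. Ram\'irez. Random polymers on the complete graph. \emph{Bernoulli} 25 (2019).
\bibitem[Dai84]{Dai84} H.~Daido. Coupling sensitivity of chaos. \emph{Prog. Theor. Phys.} 72 (1984).
\bibitem[DZ98]{DZ98} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}. Springer, second edition, 1998.
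\bibitem[ER96]{ER96} K.~D. Elworthy and S.~Rosenberg. Homotopy and homology vanishing theorems and the stability of stochastic flows. \emph{Geom. Funct. Anal.} 6 (1996).
\bibitem[FGS17]{FGS17} F.~Flandoli, B.~Gess and M.~Scheutzow. Synchronization by noise. \emph{Probab. Theory Related Fields} 168 (2017).
\bibitem[GGH25]{GGH25} B.~Gess, R.~S. Gvalani and S.~Hu. Random dynamical systems for McKean--Vlasov SDEs via rough path theory. arXiv preprint, July 2025.
\bibitem[GGH26]{GGH26} B.~Gess, R.~S. Gvalani and S.~Hu. Weak synchronisation for McKean--Vlasov SDEs. arXiv:2609.09100, 2026.
\bibitem[LY88]{LY88} F.~Ledrappier and L.-S. Young. Entropy formula for random transformations. \emph{Probab. Theory Related Fields} 80 (1988).
\bibitem[New86]{New86} C.~M. Newman. The distribution of Lyapunov exponents: exact results for random matrices. \emph{Comm. Math. Phys.} 103 (1986).
\bibitem[Rue82]{Rue82} D.~Ruelle. Large volume limit of the distribution of characteristic exponents in turbulence. \emph{Comm. Math. Phys.} 87 (1982).
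\bibitem[Szn91]{Szn91} A.-S. Sznitman. Topics in propagation of chaos. \emph{Lecture Notes in Math.} 1464, Springer, 1991.
\bibitem[TCGPT11]{TCGPT11} K.~A. Takeuchi, H.~Chat\'e, F.~Ginelli, A.~Politi and A.~Torcini. Extensive and subextensive chaos in globally coupled dynamical systems. \emph{Phys. Rev. Lett.} 107 (2011), 124101.
\bibitem[VLP21]{VLP21} D.~Velasco, J.~M. L\'opez and D.~Paz\'o. Nonuniversal large-size asymptotics of the Lyapunov exponent in turbulent globally coupled maps. \emph{Phys. Rev. E} 104 (2021), 034216.
\end{thebibliography}
\end{document}
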